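# The quasi-isometry problem for closed 3-manifold groups is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether the fundamental groups of two closed 3-manifolds are quasi-isometric. So the Behrstock–Neumann classification cannot be extended to all 3-manifolds by computable invariants. We also answer two questions about 3-manifolds glued from cusped hyperbolic pieces. If one piece is non-arithmetic, then quasi-isometry implies commensurability. If all pieces are arithmetic, it need not.

## 1. Introduction

Nguyen Phan [NP] proved an analogue of Mostow rigidity for *cusp-decomposable* manifolds, which are glued from cusped negatively curved locally symmetric pieces: the fundamental group determines the manifold. The next question is to classify manifolds glued from geometric pieces by the *quasi-isometry type* of the fundamental group. Dimension three is the central case, because there geometrization makes such gluings the general situation.

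The best previous results are the following.

* Schwartz [Sc] proved that quasi-isometry implies commensurability for a single cusped piece.
* Kapovich and Leeb [KL] proved that quasi-isometries preserve the geometric decomposition of a 3-manifold. Kuzmin [Ku] proved this for cusp-decomposable manifolds of any dimension. He asked whether quasi-isometry implies virtual isomorphism for their groups.
* Behrstock and Neumann classified graph manifold groups [BN1]. In [BN2] they treated the manifolds in which every maximal connected union of hyperbolic pieces contains a non-arithmetic piece. Their invariants are finite labelled graphs, and they describe the result as completing the classification "in all but a few exceptional cases". They asked whether quasi-isometry implies commensurability when all pieces are hyperbolic and one is non-arithmetic.
* Haïssinsky and Lecuire [HL] proved that the class of 3-manifold groups is quasi-isometrically rigid. Haïssinsky and Luo [HLu] classified Kleinian groups up to quasi-isometry.

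The word, conjugacy, membership and isomorphism problems for the groups of closed orientable 3-manifolds are decidable, and so is the homeomorphism problem [AFW, Kup]. We show that the quasi-isometry problem is different.

**Theorem A.** *There is an algorithm which, given a two-counter program, outputs triangulations of two closed orientable irreducible 3-manifolds $M,M'$ such that*
$$\pi_1M\text{ is quasi-isometric to }\pi_1M'\iff\text{the program halts}.$$
*Both manifolds admit metrics of nonpositive curvature. In particular, quasi-isometry of closed 3-manifold groups is undecidable.*

**Corollary.**

1. *The pairs of closed 3-manifolds whose groups are not quasi-isometric are not recursively enumerable. Hence no computable list of computable invariants classifies these groups up to quasi-isometry.*
2. *The optimal quasi-isometry constants between quasi-isometric closed 3-manifold groups have no computable bound in terms of their presentations.*
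3. *For each $n\ge3$, quasi-isometry is undecidable for fundamental groups of closed nonpositively curved $n$-manifolds.*

Our second theorem answers the question of Behrstock and Neumann positively and that of Kuzmin negatively.

**Theorem B.**

1. *Let $M,M'$ be compact orientable 3-manifolds glued along tori from cusped hyperbolic pieces, and suppose $M$ has a non-arithmetic piece. If $\pi_1M$ and $\pi_1M'$ are quasi-isometric, then $M$ and $M'$ have diffeomorphic finite covers.*
2. *There are two closed cusp-decomposable 3-manifolds whose groups are quasi-isometric but not commensurable.*

The manifolds in Theorem A have both arithmetic hyperbolic pieces and Seifert pieces. We do not settle decidability in the subclass where all pieces are arithmetic hyperbolic.

**Idea of the proof of Theorem A.** On an arithmetic piece, a quasi-isometry is close to an element of the commensurator. At a cusp glued to a Seifert piece, this element dilates by a rational factor. The valuations of the factor at several primes serve as counters. A quasi-isometry must carry the counters through every wall of the universal cover and keep them bounded. Hyperbolic pieces can test whether a counter is nonzero. Seifert pieces offer a choice of how to update the counters, because their boundary planes can be matched in many ways. This is enough to simulate a program.

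**Notation.** For vectors, $|t|$, $t^+=\max(t,0)$, $\lceil t\rceil$ and $\le$ are taken coordinatewise. The standard basis vectors are $e_i$, and $0\in\mathbb N$.

## 2. Quasi-isometries and pieces

Consider compact orientable 3-manifolds with a nontrivial geometric decomposition along tori. A *block* is a lift of a piece to the universal cover, and a *wall* is a lift of a gluing torus. Blocks and walls form a tree. A hyperbolic block is $\mathbb H^3$ with disjoint open horoballs removed.

Let $f:\widetilde M\to\widetilde M'$ be a quasi-isometry. We use two theorems.

**(KL)** [KL] The map $f$ induces an isomorphism $X\mapsto X'$ of the trees. It preserves the type (hyperbolic or Seifert) of each block, and $f(X)$ is within uniformly bounded Hausdorff distance of $X'$.

**(S)** [Sc] On a hyperbolic block $X$, the map $f$ is at finite distance from a unique isometry $g_X$ of $\mathbb H^3$. This isometry conjugates the lattice of $X$ to a lattice commensurable with that of $X'$.

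A wall is the coarse intersection of its two blocks, so $f$ induces uniform quasi-isometries between walls. Identify concentric horospheres along the geodesics to their centre. Then $g_X$ maps each wall of $X$ to the corresponding wall by a similarity at finite distance from $f$. Hence *the scale factors of these similarities are uniformly bounded above and away from zero.*

There is an elementary converse.

**Lemma 2.1.** *Suppose we are given an isomorphism of the trees and homeomorphisms $X\to X'$ that take walls to the corresponding walls. Suppose these are quasi-isometries with uniform constants, and the two maps on each wall are at uniformly bounded distance. Then $\widetilde M$ and $\widetilde M'$ are quasi-isometric.*

*Proof.* Distinct walls are uniformly separated, so a sufficiently short path meets at most two blocks. The union of the maps is therefore coarsely Lipschitz. The same holds for the union of their inverses, and the two unions are coarsely inverse. ∎

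## 3. An undecidable counter problem

A *token system* on $k$ places consists of finite nonempty sets $R_1,\dots,R_k\subset\mathbb N^k\times\mathbb N^k$. A set $D\subset\mathbb N^k$ is *closed* if, whenever $d\in D$ and $d_i>0$, there are $(a,b)\in R_i$ and $d'\in D$ with
$$d'\ge(d-a)^++b.\tag{1}$$
The system is *stable* if some finite closed set contains a nonzero vector. The downward closure of a closed set is closed.

A *two-counter program* has counters $c_1,c_2$, initially zero, a halting label, and finitely many labelled instructions. Each instruction has one of two forms:

* increment $c$ and go to $\ell'$;
* if $c=0$ go to $\ell'$, and otherwise decrement $c$ and go to $\ell''$.

Halting is undecidable for these programs [Mi]. The use of a reserve and a clock below is modelled on arguments for reset nets and lossy counter machines [DFS, May].

**Proposition 3.1.** *From a two-counter program one can compute a token system which is stable if and only if the program halts.*

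*Proof.* The places are of two kinds. The *registers* are $c_1,c_2$, a reserve $r$ and a clock $w$. The *states* are $\mathsf{home}$, $\mathsf{halt}$, two states $\ell,\ell^+$ for each instruction, and a third state $\ell^0$ for each test instruction.

A transition moves a token from one state to another, and may also move a token between registers:

| Transition | Register move | Present for |
|---|---|---|
| $\mathsf{home}\to$ first instruction | none | |
| $\ell\to\ell^+$ | $r\to w$ | every instruction |
| $\ell^+\to\ell'$ | $r\to c$ | an increment of $c$ |
| $\ell^+\to\ell''$ | $c\to r$ | a test of $c$ |
| $\ell^+\to\ell^0$ and $\ell^0\to\ell'$ | none | a test of $c$ |
| $\mathsf{halt}\to\mathsf{halt}$ | $x\to r$ | each $x\in\{c_1,c_2,w\}$ |
| $\mathsf{halt}\to\mathsf{home}$ | none | |

For a state $q$, let $R_q$ consist of the pairs $(e_q+e_x,\,e_{q'}+e_y)$ given by the transitions $q\to q'$ with register move $x\to y$. Omit $e_x,e_y$ if there is no register move.

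Say that $\mathsf{home}$ *forbids* $c_1$ and $c_2$, and that $\ell^0$ forbids the counter tested by $\ell$. Nothing else is forbidden. For a register $x$ put
$$R_x=\{(e_q,e_q): q\text{ is a state that does not forbid }x\}.$$

Suppose the program halts in $n$ steps. Start from $e_{\mathsf{home}}+2ne_r$ and run the program. Then return all register tokens to $r$ and go home. The vectors visited form a finite closed set. Indeed, the next transition verifies (1) for the occupied state $q$, and $(e_q,e_q)$ verifies (1) for each nonempty register.

Conversely, let $D$ be finite and closed, and suppose it contains a nonzero vector. Let $D_0$ be the set of its elements with the largest coordinate sum. In every pair $(a,b)$ the two vectors have the same sum. So for $d\in D_0$, inequality (1) forces $a\le d$ and $d'=d-a+b\in D_0$. Thus every configuration in $D_0$ has two properties:

* (i) any chosen state token can make some transition, including its register move, without leaving $D_0$;
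* (ii) if a register is nonempty, then some occupied state does not forbid it.

By (ii) there is a state token. Choose one that is not at $\mathsf{home}$, if there is one, and move it repeatedly by (i). It must reach $\mathsf{halt}$, since otherwise the clock grows without bound. It must then reach $\mathsf{home}$, since otherwise the reserve grows without bound. In this way we can bring all state tokens home. By (ii), we then have $c_1=c_2=0$.

Now move one token repeatedly and leave the others at home. It decrements $c$ only when $c>0$. By (ii), it visits $\ell^0$ only when the tested counter is zero. So it executes the program correctly from zero counters. As before, it reaches $\mathsf{halt}$. ∎

It remains to construct, from a token system, two manifolds whose groups are quasi-isometric exactly when the system is stable.

## 4. Cusps of Bianchi groups

Fix distinct odd primes $p_0,p_1,\dots,p_k$. For $t\in\mathbb Z^k$ write $p^t=p_1^{t_1}\cdots p_k^{t_k}$. The prime $p_0$ will only be used to divide cusps into two classes.

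Let $K\subset\mathbb C$ be an imaginary quadratic field in which all the $p_i$ are inert and whose ring of integers $\mathcal O$ has units $\pm1$. There are infinitely many such fields by Dirichlet's theorem. The cusp points of $\mathrm{SL}_2(\mathcal O)$ form $\mathbb P^1(K)$.

The *content* of a nonzero vector in $K^2$ is the fractional ideal generated by its coordinates. In each ideal class choose an integral ideal prime to all the $p_i$. Each line $\xi\in\mathbb P^1(K)$ then contains a vector $x_\xi$, unique up to sign, whose content is a chosen ideal. We call the class of this ideal the *class* of $\xi$. Recall that $\mathrm{SL}_2(\mathcal O)$ is transitive on the vectors with a given content.

For $0\le i\le k$, put $z_i(\xi)=1$ if $\xi\equiv\infty\pmod{p_i}$, and $z_i(\xi)=0$ otherwise. Every combination of a class and values of $z_0,\dots,z_k$ occurs, because $\mathrm{SL}_2(\mathcal O)$ surjects onto $\prod_i\mathrm{SL}_2(\mathcal O/p_i)$.

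The translations at $\xi$ are
$$n_\xi(a):y\mapsto y+a\det(x_\xi,y)\,x_\xi\qquad(a\in\mathbb C).$$
They make each horosphere at $\xi$ an affine space over $\mathbb C$.

Let $g$ be an element of $\mathrm{GL}_2(K)$, possibly precomposed with complex conjugation. Write $gx_\xi=c\,x_{g\xi}$ and define
$$\lambda_g(\xi)=\frac{c^2}{\det g},\qquad \tau_g(\xi)=\big(v_{p_i}(\lambda_g(\xi))\big)_{i=1}^k\in\mathbb Z^k .$$
These are unchanged when the matrix is multiplied by a scalar. Direct calculation gives
$$g\,n_\xi(a)\,g^{-1}=n_{g\xi}(\lambda_g(\xi)\,a),\tag{2}$$
with $\bar a$ in place of $a$ on the right in the conjugate-linear case. For $g\in\mathrm{SL}_2(\mathcal O)$ we have $\lambda_g\equiv1$.

**Lemma 4.1.** *For each such $g$ there is $\delta(g)\in\mathbb N^k$ with the following properties.*

* *(a) $|\tau_g(\xi)|\le\delta(g)$ for all $\xi$.*
* *(b) For any choice of signs there is $\xi$ with $\tau_g(\xi)=(\pm\delta_1,\dots,\pm\delta_k)$.*
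* *(c) If $\delta_i>0$, there is $\xi$ with $|\tau_g(\xi)|=\delta(g)$ and $z_i(g\xi)\ne z_i(\xi)$.*
* *(d) If $C^{-1}\le|\lambda_g(\xi)|\le C$ for all $\xi$, then $\delta(g)$ is bounded in terms of $C$ and the fixed arithmetic data.*

*In (b) and (c) the value of $z_0(\xi)$ can also be prescribed.*

*Proof.* Work first at one prime $p=p_i$. After scaling, the matrix of $g$ has Smith form $u\,\mathrm{diag}(1,p^{\delta_i})\,u'$ over the localization of $\mathcal O$ at $p$. This defines $\delta_i$. Let $(y_1,y_2)$ be $u'x_\xi$, or $u'\bar x_\xi$ in the conjugate-linear case. This vector is primitive at $p$, so
$$\tau_g(\xi)_i=2\min(v_p(y_1),\delta_i)-\delta_i.\tag{3}$$
This proves (a). It also shows that each value $\pm\delta_i$ is taken on a nonempty $p$-adically open set.

Suppose $\delta_i>0$. Then $g$ has rank one modulo $p$. Let $\kappa$ be its kernel line and $\iota$ its image line. We have
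$$\xi\not\equiv\kappa\ \Rightarrow\ \tau_i=-\delta_i,\ \ g\xi\equiv\iota;\qquad\quad g\xi\not\equiv\iota\ \Rightarrow\ \tau_i=\delta_i,\ \ \xi\equiv\kappa.\tag{4}$$
If $\iota=\infty$, take $\xi\not\equiv\kappa,\infty$. If $\kappa=\infty$, take $g\xi\not\equiv\iota,\infty$. If neither holds, take $\xi\equiv\infty$. In each case we get a nonempty open set on which $|\tau_i|=\delta_i$ and $z_i(g\xi)\ne z_i(\xi)$.

By weak approximation, $\mathbb P^1(K)$ is dense in the product of any finitely many of its completions. This gives (b) and (c), with $z_0(\xi)$ prescribed.

For (d), write $\mathrm N$ for the ideal norm. Up to a bounded factor,
$$|\lambda_g(\xi)|=|\det g|^{-1}\,\mathrm N(\operatorname{content}gx_\xi)/\mathrm N(\operatorname{content}x_\xi).$$
The ratio of norms is a product of locally constant local factors, and all but finitely many of these are identically $1$. By weak approximation, choose two cusps that give the two extreme values at $p_i$ and equal factors at every other prime. Their values of $|\lambda_g|$ have ratio $p_i^{2\delta_i}$, up to a bounded factor. ∎

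Call $g$ *standard of size $d\in\mathbb N^k$* if it is a matrix over $\mathcal O$ with determinant $p^d$.

**Lemma 4.2.**

* *(a) If $g$ is standard of size $d$, then at every cusp $\eta$ we have $\lambda_g(\eta)=p^{\tau_g(\eta)}$, with $|\tau_g(\eta)|\le d$ and $\tau_g(\eta)\equiv d\pmod2$.*
* *(b) Let $\xi,\xi'$ have the same class, let $\tau\in\mathbb Z^k$, and set $\tau_0=0$. There is a standard $g$ of size $|\tau|$ with $g\xi=\xi'$ and $\lambda_g(\xi)=p^\tau$. It can be chosen to preserve the function $z_i$ for every $0\le i\le k$ such that $\tau_i=0$ and $z_i(\xi)=z_i(\xi')$.*

*Proof.* (a) Both $g$ and $p^dg^{-1}$ are integral. So the content of $gx_\eta$ is that of $x_\eta$ times an ideal dividing $p^d$. The primes are inert, so this ideal is $(p^j)$ with $0\le j\le d$. Hence $gx_\eta=\pm p^jx_{g\eta}$ and $\lambda_g(\eta)=p^{2j-d}$.

(b) Choose $\gamma\in\mathrm{SL}_2(\mathcal O)$ with $\gamma x_\xi=x_{\xi'}$. The module $\xi\cap\mathcal O^2$ is a direct summand of $\mathcal O^2$; let $\pi$ be a projection onto it. Write $p^\tau=m/n$ in lowest terms. Then
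$$g_0=\gamma\,(m\pi+n(1-\pi))$$
has determinant $mn$ and sends $x_\xi$ to $mx_{\xi'}$. This gives the first assertion.

Let $i$ be as in the second assertion. Then $g_0$ is invertible modulo $p_i$. If $\xi\equiv\xi'\equiv\infty$, it fixes $\infty$ modulo $p_i$. Otherwise both $g_0\infty$ and $\infty$ differ from $\xi'$ modulo $p_i$, so some $n_{\xi'}(a)$ carries the first to the second. By the Chinese remainder theorem, a single $a\in\mathcal O$ works for all these $i$. Take $g=n_{\xi'}(a)g_0$. ∎

**Remark 4.3.** Let $\Gamma,\Gamma'$ be torsion-free subgroups of finite index in $\mathrm{SL}_2(\mathcal O)$. A standard matrix $g$ descends to an isometry between finite covers of the two quotients of $\mathbb H^3$. After an adjustment in the cusp collars, it gives a bilipschitz homeomorphism of the two blocks, equal to the induced similarity on each wall. The constant depends only on $\Gamma'g\Gamma$. Standard matrices of bounded size lie in finitely many double cosets, since $\mathcal O^2$ has finitely many submodules of a given index. So they give uniformly bilipschitz maps.

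Let $\Gamma_K$ be the principal congruence subgroup of level $p_0\cdots p_k$. It is torsion-free, its cusp groups consist of translations, and it preserves each $z_i$. Call a cusp *inner* if $z_0=0$ and *outer* if $z_0=1$.

**Lemma 4.4.** *Suppose we are given finitely many triples $(K,h^{\rm in},h^{\rm out})$, with $h^{\rm in},h^{\rm out}\in\mathbb Z^k$. Write $h(\xi)=h^{\rm in}$ at inner cusps and $h(\xi)=h^{\rm out}$ at outer cusps. One can compute a single integer $N>0$ and, for each triple, a finite-index subgroup $\Gamma\le\Gamma_K$ such that $n_\xi(Np^{h(\xi)})$ is a primitive element of the cusp group $\Gamma_\xi$ for every $\xi$.*

*Proof.* The rational numbers $a$ with $n_\xi(a)\in\Gamma_K$ form a group $\ell_\xi\mathbb Z$ with $\ell_\xi>0$. The element $n_\xi(\ell_\xi)$ is primitive, and by (2) it defines a slope on the corresponding cusp of $\Gamma_K\backslash\mathbb H^3$.

For sufficiently divisible $N$, the numbers $m_\xi=Np^{h(\xi)}/\ell_\xi$ are large integers. By Thurston's hyperbolic Dehn filling theorem for orbifolds [Th, DM], filling these slopes with cone orders $m_\xi$ gives a hyperbolic orbifold. So $n_\xi(\ell_\xi)$ has order exactly $m_\xi$ in a linear quotient of $\Gamma_K$. By residual finiteness the same holds in a finite quotient. Let $\Gamma$ be the kernel of the map to that finite quotient.

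Fundamental polyhedra for Bianchi groups are computable [Sw]. Hence so are a triangulation of the truncated manifold $\Gamma_K\backslash\mathbb H^3$, matrices for its generators, and the slopes. We then search over integers $N$ and homomorphisms to finite groups. By the preceding paragraph, the search terminates. ∎

We call $h(\xi)$ the *height* of the cusp and $n_\xi(Np^{h(\xi)})$ its *marked slope*.

## 5. The two manifolds

Fix a token system $R_1,\dots,R_k$. Choose distinct fields $K_0,K_1,\dots,K_k,K_1',\dots,K_k'$ as in Section 4.

The Seifert pieces are a *hub* $\Sigma$ and pieces $\Sigma_{i,j}$, for $1\le i\le k$ and $j\in\{0,1\}$. Each is $F\times S^1$, where $F$ is an oriented genus-one surface with as many boundary components as the table below requires.

The hyperbolic pieces are the truncated manifolds given by Lemma 4.4, with these fields and heights:

| Piece | Field | Inner height | Outer height | Outer cusp $\xi$ is glued to |
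|---|---|---|---|---|
| $T_i$ | $K_i$ | $0$ | $0$ | $\Sigma_{i,z_i(\xi)}$ |
| $U_{i,j,u}$ | $K_i'$ | $2b$ | $\alpha$ | $\Sigma_{i,j}$ |
| $U_i^*$ | $K_i'$ | $0$ | $0$ | $\Sigma_{i,0}$ |
| $S_\beta$ | $K_0$ | $\beta$ | $\beta$ | $\Sigma$ |

**Every inner cusp is glued to the hub.** The index $u=(a,b,\alpha)$ runs over all triples with
$$(a,b)\in R_i,\qquad\alpha\in(2\mathbb Z)^k,\qquad|\alpha|\le2a.$$

In $M$ the index $\beta$ runs over $\{0,\pm e_1,\dots,\pm e_k\}$. In $M'$ it runs over $\{\pm e_1,\dots,\pm e_k\}$. Apart from $S_0$, the two manifolds have identical hyperbolic pieces.

Each gluing map is affine, reverses the boundary orientations, and sends the oriented fibre to the marked slope. Such a map exists because the slope is primitive.

The manifolds $M,M'$ are closed, connected, orientable and irreducible, and we can compute triangulations of them. No two Seifert pieces are adjacent, so this is their geometric decomposition. They are Haken and contain hyperbolic pieces, so they admit nonpositively curved metrics [Le].

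## 6. A quasi-isometry gives a finite closed set

**Proposition 6.1.** *If $\pi_1M$ and $\pi_1M'$ are quasi-isometric, then the token system is stable.*

*Proof.* Let $f:\widetilde M\to\widetilde M'$ be a quasi-isometry.

*Fields and hubs are preserved.* Suppose corresponding hyperbolic blocks $X,X'$ have fields $K,K'$. By (S), $g_X$ maps $\mathbb P^1(K)$ onto $\mathbb P^1(K')$. A Möbius map is determined by three values. So $K=K'$, and $g_X$ has the form considered in Lemma 4.1. The hub is the only Seifert piece adjacent to pieces with field $K_0$. Hence hub blocks correspond to hub blocks.

*Each Seifert block carries a vector.* Let $Y=\widetilde F\times\mathbb R$ be a Seifert block, with the fibre of $F\times S^1$ given length one. On each wall of $Y$, the map $f$ is at finite distance from an affine map, induced by the neighbouring hyperbolic block.

Take vertical lines in two different walls of $Y$. They stay a bounded distance apart, so their affine images do too. Distinct boundary lines of $\widetilde F'$ diverge. The images are therefore vertical and have the same velocity $\mu(Y)\ne0$.

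Suppose a wall of $Y$ is the cusp $\xi$ of a hyperbolic block $X$. Let $h$ be the height of $\xi$ and $h'$ the height of $g_X\xi$. By (2),
$$\lambda_{g_X}(\xi)\,Np^h=\mu(Y)\,Np^{h'}.$$
Thus $\mu(Y)\in K\cap\mathbb R=\mathbb Q$. Let $t(Y)\in\mathbb Z^k$ be its vector of valuations. Then on every wall of $Y$,
$$t(Y)=\tau_{g_X}(\xi)+h-h'.\tag{5}$$

By Section 2, all the numbers $|\lambda_{g_X}(\xi)|$ are uniformly bounded above and away from zero. By Lemma 4.1(a),(d), the vectors $t(Y)$ are bounded. So the set
$$D=\big\{\lceil|t(Y)|/2\rceil:\ Y\text{ a hub block}\big\}$$
is finite.

*$D$ contains a nonzero vector.* A block $X$ over $S_0$ corresponds to a block over some $S_\beta$ with $\beta\ne0$. By Lemma 4.1(b) and (5), some adjacent hub block has $|t|=\delta(g_X)+|\beta|\neq0$.

*$D$ is closed.* Let $Y$ be a hub block, put $t=t(Y)$, and suppose $t_i\ne0$.

Choose a block $X$ over $T_i$ adjacent to $Y$. The block $X'$ also lies over $T_i$, so all heights are zero and $\delta(g_X)\ge|t|$. By Lemma 4.1(c) there is an outer cusp $\xi$ with
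$$|\tau_{g_X}(\xi)|\ge|t|,\qquad z_i(g_X\xi)\ne z_i(\xi).$$
The cusp $g_X\xi$ is also outer, because hub blocks are preserved. Let $Y_1$ be the Seifert block at $\xi$. Then $|t(Y_1)|\ge|t|$. One of $Y_1,Y_1'$ lies over $\Sigma_{i,0}$ and the other lies over $\Sigma_{i,1}$.

The one over $\Sigma_{i,0}$ is adjacent to a block over $U_i^*$. The corresponding neighbour of the other has field $K_i'$, so it lies over some $U_{i,1,(a,b,\alpha)}$. Let $X_1$ be the member of this pair that lies in $\widetilde M$. The outer heights of the pair differ by $\pm\alpha$, so (5) and Lemma 4.1(a) give
$$\delta(g_{X_1})\ge(|t|-2a)^+.$$
The inner heights differ by $\pm2b$. By Lemma 4.1(b), with suitable signs, some inner cusp of $X_1$ leads to a hub block $Y_2$ with
$$|t(Y_2)|=\delta(g_{X_1})+2b\ge(|t|-2a)^++2b.$$
Dividing by two and rounding up gives (1). ∎

## 7. Extending maps over Seifert blocks

For the converse we must prescribe which walls of two Seifert blocks are matched, and by which linear maps. The next lemma adds this control to the "fattened tree" theorem of [BN1].

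Let $F,F'$ be compact oriented hyperbolic surfaces of genus one with geodesic boundary, each with at least two boundary components. The *label* of a boundary line of $\widetilde F$ or $\widetilde F'$ is the boundary component that it covers. On a boundary plane of $\widetilde F\times\mathbb R$ or $\widetilde F'\times\mathbb R$ we use coordinates $(x,s)$, where $x$ is oriented arclength.

**Lemma 7.1.** *Let $\Omega\subset\pi_0(\partial F)\times\pi_0(\partial F')$ project onto both factors. Fix $\mu>0$ and a finite set $\mathcal L$ of linear maps*
$$(x,s)\mapsto(\sigma x,\ \nu x+\mu s),\qquad\sigma>0.$$
*Choose $L_\rho\in\mathcal L$ for each $\rho\in\Omega$. Then there is a constant $C$ with the following property.*

*Let $A$ be an affine map with linear part in $\mathcal L$, from a boundary plane of $\widetilde F\times\mathbb R$ to one of $\widetilde F'\times\mathbb R$. There is a homeomorphism $\Phi:\widetilde F\times\mathbb R\to\widetilde F'\times\mathbb R$ such that:*

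* *$\Phi$ is a $C$-quasi-isometry, and on the given plane it has the same image as $A$ and is within $C$ of $A$;*
* *the labels of any other boundary plane and its image form a pair $\rho\in\Omega$, and on that plane $\Phi$ is within $C$ of an affine map with linear part $L_\rho$.*

*Proof.* We build combinatorially identical tilings of $\widetilde F$ and $\widetilde F'$ by discs of bounded diameter.

**Triangulations.** Fix a pair $\omega\in\Omega$. Call its two labels *white* and all other labels *dark*. Regard boundary components as punctures, and triangulate $F$ as follows. Start with the two-triangle triangulation of the torus with the white puncture. Thicken one edge into a stack of bigons, one for each dark puncture. In each bigon draw a loop from a corner around its dark puncture, and join that corner to the puncture inside the loop. Do the same for $F'$.

Realize the edges by geodesic arcs orthogonal to the boundary, so that the "triangles" are right-angled hexagons. Lift them to the universal covers, where the "vertices" are boundary lines. Each triangle is either *white* (three white vertices) or *dark* (one dark and two white vertices). The white–white edge of a dark triangle borders a white triangle.

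In $F$, the dual graph of the white triangles is a subdivided theta graph. From any directed edge of this graph, non-backtracking paths reach every vertex. Hence:

$(*)$ After entering a white triangle through any edge, one can continue through white triangles, without backtracking, into a dark triangle with any prescribed dark label.

**Sectors.** A *sector* is one of the two sides of an edge in the universal cover. Suppose the edge joins vertices $l,m$. Consider a finite connected union of triangles in the sector that contains the first triangle. Its outer edges form a chain of vertices
$$l=v_0,\ v_1,\ \dots,\ v_n=m.$$
Adding the triangle beyond an outer edge inserts one vertex into the chain.

We match vertices, edges and sectors inductively. To each matched pair of vertices $l,l'$ we assign an affine map
$$(x,s)\mapsto(\varphi_l(x),\ \psi_l(x)+\mu s)$$
with the required linear part. Consider matched edges with endpoints $x_l,x_m$ and $x_l',x_m'$. Their *errors* are $x_l'-\varphi_l(x_l)$ and $x_m'-\varphi_m(x_m)$. Their *jump* is $|\psi_l(x_l)-\psi_m(x_m)|$. We shall keep errors and jumps bounded.

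To start, use $A$ on the given pair of lines. Choose an edge from each of them to a white vertex, so that the error on the given lines is bounded. Match the two white vertices, and choose their affine map so that the other error and the jump vanish. Match the two pairs of sectors so as to preserve orientation.

Given two matched sectors, we cut a tile from each in three steps.

**Step 1: control the errors on $l$ and $m$.** Begin with the first triangle of each sector. Repeatedly adding a triangle on the first edge $v_0v_1$ advances the endpoint of this edge along $l$. Each advance is bounded above and below, and at least every second $v_1$ is white.

Let $\Delta,\Delta'$ be the total advances along $l,l'$, and let $\sigma$ be the slope of $\varphi_l$. With a bounded positive number of additions on each side, we can make $v_1,v_1'$ white and give $\Delta'-\sigma\Delta$ either sign. So we can change the error on $l$ by a bounded amount, in the direction opposite to its present sign. The new error has absolute value at most the maximum of the old absolute value and a constant.

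Do the same at $m$. From now on the first and last edges of each chain are left unchanged. The interior of each chain has at least two vertices, and begins and ends with a white one.

**Step 2: match the labels.** If the interior of a chain has no dark vertex, insert one, directly or by $(*)$. On either side of an interior dark vertex two operations are available.

* We can insert a single white vertex, by adding the adjacent dark triangle.
* That operation creates an outer edge facing a white triangle. So by $(*)$ we can insert a string with exactly one dark vertex, of any prescribed label.

Thus we can enlarge the word of interior dark labels to any word that contains it as a subsequence. We can then lengthen each interior run of white vertices by any amount.

Since $\Omega$ projects onto both factors, there is a sequence $\rho_1,\dots,\rho_j\in\Omega$ whose first and second coordinates contain, as subsequences, the dark words of the first and second chains. For large $r$ we can therefore give the two interiors the labels specified by the two coordinates of
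$$\omega^r\rho_1\,\omega^r\rho_2\cdots\omega^r\rho_j\,\omega^r.$$
The resulting unions of triangles are the two tiles. Match their vertices and outer edges in order.

Up to deck transformations, Step 1 has only finitely many possible outcomes. So the tiles can be taken to have uniformly bounded size.

**Step 3: choose the affine maps on the new vertices.** The linear parts are prescribed. On a new vertex $v$, choose one endpoint of an outer edge. Normalize $\varphi_v$ so that the error there is zero. Normalize $\psi_v$ so that its value there is $\frac12(\psi_l(x_l)+\psi_m(x_m))$, where $x_l,x_m$ are the endpoints of the edge bounding the sector.

The tiles have bounded size. So the errors on new vertices are bounded, and each new jump is at most half the old jump plus a constant.

**Conclusion.** Repeat these steps in the sectors beyond the outer edges. The tiles exhaust both surfaces, and all errors and jumps remain uniformly bounded.

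Choose a homeomorphism $\varphi:\widetilde F\to\widetilde F'$ that respects the matched tiles and their sides. It is a uniform quasi-isometry, because both surfaces are uniformly quasi-isometric to the common dual tree of the tilings. By the bound on errors, it is uniformly close to $\varphi_l$ on each line $l$.

By the bound on jumps, the functions $\psi_l$ extend to a continuous function $\psi$ on $\widetilde F$ with uniformly bounded oscillation on tiles. This function is coarsely Lipschitz. Put
$$\Phi(y,s)=(\varphi(y),\ \psi(y)+\mu s).$$
Both $\Phi$ and its inverse are uniformly coarsely Lipschitz, and $\Phi$ has the required boundary behaviour. ∎

## 8. A finite closed set gives a quasi-isometry

**Proposition 8.1.** *If the token system is stable, then $\pi_1M$ and $\pi_1M'$ are quasi-isometric.*

*Proof.* Let $D$ be a finite closed set that contains a nonzero vector. We may assume $D$ is downward closed. Put
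$$E=\{t\in(2\mathbb Z)^k:|t|/2\in D\},$$
$$E_i=\{t\in E:(|t|/2-a)^++b\in D\text{ for some }(a,b)\in R_i\}.$$
Each of these finite sets is closed under replacing $t$ by an even vector $t'$ with $|t'|\le|t|$. If $t\in E$ and $t_i\ne0$, then $t\in E_i$.

Consider triples consisting of a Seifert piece of $M$, a Seifert piece of $M'$, and a vector. Call the following triples *admissible*:
$$(\Sigma,\Sigma,t)\ \text{ and }\ (\Sigma_{i,j},\Sigma_{i,j},t)\quad\text{for }t\in E;\qquad\quad(\Sigma_{i,j},\Sigma_{i,1-j},t)\quad\text{for }t\in E_i.$$
A standard matrix $g$ between two hyperbolic blocks determines a triple at each cusp $\eta$. It consists of the Seifert pieces at $\eta$ and $g\eta$, and the vector
$$t'=\tau_g(\eta)+h(\eta)-h'(g\eta).$$
Call $g$ *safe* if all these triples are admissible.

**Claim.** *For each admissible triple with vector $t$, there is a relation $\Omega$ between the boundary tori of its two pieces, projecting onto both sides, with the following property. If cusps $\xi,\xi'$ represent related tori, and $\tau=t-h(\xi)+h'(\xi')$, then there is a safe standard $g$ of size $|\tau|$ with $g\xi=\xi'$ and $\lambda_g(\xi)=p^\tau$.*

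To *pair* two hyperbolic pieces with the same field will mean to relate all their tori on the given Seifert pieces that have equal class and equal $z_0$. Every such torus gets a partner, because all combinations of class and values $z_i$ occur. We always take $g$ from Lemma 4.2(b). In particular $g$ preserves $z_0$, and we estimate $t'$ by Lemma 4.2(a).

*Case 1: the two Seifert pieces have the same name.* Relate each cusp of a hyperbolic piece other than $S_0$ to the identical cusp in $M'$. The heights cancel, so $\tau=t$, and every $t'$ is even with $|t'|\le|t|$.

The Seifert pieces at $\eta$ and $g\eta$ have the same name, except possibly at outer cusps of $T_i$. For $T_i$ there are two possibilities. If $t_i=0$, then $g$ preserves $z_i$, so the names agree there too. If $t_i\ne0$, then $t\in E_i$, so $t'\in E_i$. In both cases $g$ is safe.

For the hub we must also provide a partner for $S_0$. Pair it with $S_\beta$, chosen as follows.

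* If $t\ne0$, choose $i$ with $t_i\ne0$ and put $\beta=-\operatorname{sgn}(t_i)e_i$. Then $|\tau|=|t|-e_i$. Every $t'=\tau_g(\eta)-\beta$ is even and satisfies $|t'|\le|t|$.
* If $t=0$, choose $i$ with $e_i\in D$ and put $\beta=e_i$. Then every $t'$ lies in $\{0,-2e_i\}\subset E$.

*Case 2: the triple is $(\Sigma_{i,0},\Sigma_{i,1},t)$, with $t\in E_i$.* Pair $T_i$ with $T_i$, and pair $U_{i,0,u}$ with $U_{i,1,u}$ for each $u$. The heights cancel, so every $t'$ lies in $E_i$ and $g$ is safe.

It remains to pair $U_i^*$. Choose $(a,b)\in R_i$ as in the definition of $E_i$. Put $\alpha=-\operatorname{sgn}(t)\min(|t|,2a)$, coordinatewise, and pair $U_i^*$ with $U_{i,1,(a,b,\alpha)}$. Then
$$|\tau|=|t+\alpha|=(|t|-2a)^+,$$
and all the vectors $t'$ are even.

* At an inner cusp, $|t'|\le(|t|-2a)^++2b$. So $t'\in E$.
* At an outer cusp, $|t'|\le|\tau|+|\alpha|=|t|$. So $t'\in E_i$.

Thus $g$ is safe. The triple $(\Sigma_{i,1},\Sigma_{i,0},t)$ is treated in the same way, with the sign of $\alpha$ reversed. This proves the Claim.

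**Linear parts on walls.** For a gluing torus $c$, let $J_c:\mathbb R^2\to\mathbb C$ be the linear part of the gluing, from Seifert coordinates to cusp coordinates. It does not depend on the lift, and $J_c(0,1)=Np^{h(c)}$. By our choice of orientations, all the $J_c$ have determinants of the same sign. So multiplication by $p^\tau$ becomes, in Seifert coordinates,
$$J_{c'}^{-1}\,p^\tau J_c:(x,s)\mapsto(\sigma x,\ \nu x+p^ts),\qquad\sigma>0,\quad t=\tau+h(c)-h'(c').\tag{6}$$
Only finitely many such maps have $t\in E$.

**The induction.** We work outward in the trees, starting from a pair of hub blocks with $t=0$.

On a pair of Seifert blocks with an admissible triple, apply Lemma 7.1 with $\mu=p^t$, the relation from the Claim, and the linear maps (6). The initial affine map is the one induced by the preceding hyperbolic block. For the first pair, take any affine map of the form (6) between related walls.

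Across each new wall, the Claim provides a safe standard matrix with the correct linear part. Compose it with an element of the target cusp group, so that its translation part is also correct up to bounded error. This is possible because there are only finitely many cusp tori. The matrix remains safe and has the same size. By safety, each further wall of this hyperbolic block leads to an admissible triple, so the induction continues.

The process yields an isomorphism of the trees. It uses finitely many sets of data in Lemma 7.1, and standard matrices of bounded size. By Remark 4.3, all the block maps are uniform quasi-isometries. They agree on walls up to uniformly bounded error, so Lemma 2.1 applies. ∎

**Proof of Theorem A.** Combine Propositions 3.1, 6.1 and 8.1 with the effective construction in Section 5. ∎

**Proof of the Corollary.** (1) The non-halting programs are not recursively enumerable. A computable complete list of computable invariants would enumerate the non-quasi-isometric pairs, by searching for an invariant that differs.

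(2) A quasi-isometry of groups is the same as a pair of $L$-Lipschitz maps, fixing the identities, whose two compositions are within $L$ of the identity, for some $L$. The word problem for 3-manifold groups is uniformly solvable [AFW]. So, by König's lemma, the nonexistence of such a pair for a given $L$ is detected by a finite search. A computable bound on $L$ would then contradict (1).

(3) Take $M\times T^{n-3}$ and $M'\times T^{n-3}$. By [KKL], a quasi-isometry between the universal covers of closed nonpositively curved manifolds induces quasi-isometries between their non-Euclidean de Rham factors. Here those factors are $\widetilde M$ and $\widetilde M'$. ∎

## 9. Quasi-isometry and commensurability

### 9.1. Proof of Theorem B(1)

The case of a single piece is Schwartz's theorem, so we assume that the decompositions are nontrivial. We use the following consequence of Wise's virtually special quotient theorem [Wi, Theorem 15.6 and Chapter 17] and the Dehn filling theorem [Os, GM]. See also [HL, §5.1].

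**(W)** Let $\Gamma$ be the group of an orientable finite-volume hyperbolic 3-manifold, with cusp groups $P_1,\dots,P_r$. There are finite-index subgroups $P_i^0\le P_i$ such that, for any finite-index subgroups $P_i'\le P_i^0$, some finite-index normal subgroup of $\Gamma$ meets each $P_i$ exactly in $P_i'$.

Let $Q$ be the group of self-quasi-isometries of $\widetilde M$ modulo bounded distance. It contains $G=\pi_1M$. Through the given quasi-isometry it also contains $G'=\pi_1M'$.

By (KL), $Q$ acts on the tree, with finitely many orbits. By (S), the stabilizer of a vertex $v$ acts on its copy of $\mathbb H^3$ through a group $H_v$. This group contains the commensurable lattices $G_v$ and $G'_v$, and commensurates them.

Each cusp $e$ has a rational translation space $V_e=G_e\otimes\mathbb Q$. At a wall, the two adjacent blocks have the same $V_e$. An element $q\in Q$ induces the same map $V_e\to V_{qe}$ from both sides, because two affine maps at finite distance have equal linear parts.

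**Step 1: each $H_v$ is a lattice.** This argument is from [BN2]. At a non-arithmetic vertex it follows from Margulis's commensurator theorem [Mar].

Suppose $H_v$ is discrete, and let $e$ join $v$ to $w$. The stabilizer of $e$ acts on $V_e$ through a finite group. So the stabilizer of this cusp in $H_w$ preserves each horoball centred there. The $H_w$-orbit of such a horoball therefore has at most one member at each cusp point, and it consists of finitely many $G_w$-orbits. If the horoball is small, the members of its orbit are disjoint. A group that preserves a family of at least three disjoint horoballs is discrete. So $H_w$ is discrete, and we conclude by induction along the tree.

**Step 2: make the vertex groups equal.** Cusp and wall stabilizers act on the spaces $V_e$ through finite groups. So we can choose a $Q$-invariant family of lattices $\Lambda_e\subset V_e$.

The indices of $G_v$ and $G'_v$ in $H_v$ are bounded by some number $J$. Let $H_v^0$ be the intersection of all subgroups of $H_v$ of index at most $J$. Apply (W) to $H_v^0$, for one $v$ in each $Q$-orbit, and take the normal core of the result in $H_v$. For sufficiently divisible $n$, this gives a $Q$-invariant family of finite-index subgroups
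$$N_v\lhd H_v,\qquad N_v\le G_v\cap G_v',$$
whose cusp groups are exactly the lattices $n\Lambda_e$.

Now $G$ maps onto the fundamental group of a finite graph of finite groups, with vertex groups $G_v/N_v$ and edge groups $G_e/n\Lambda_e$. This quotient is virtually free. The preimage of a free subgroup of finite index has vertex groups exactly $N_v$. The same applies to $G'$. After passing to finite covers, we may thus assume that $G_v=G_v'=N_v$ for all $v$.

**Step 3: build a common cover.** We adapt Leighton's counting argument [Lei]; compare [Sh].

A *piece matching* is an isometry from a complete hyperbolic piece of $M$ to one of $M'$, induced by an element of $Q$. A *torus matching* is an isomorphism between the fundamental groups of two co-oriented gluing tori, one in $M$ and one in $M'$, induced by an element of $Q$. There are finitely many of each.

Let $e$ be an oriented edge from $v$ to $w$. The stabilizer of its cusp in $H_v/N_v$ acts on $n\Lambda_e$. Let $m_e$ and $f_e$ be the orders of the kernel and the image of this action. Then $f_e=f_{\bar e}$, since both images are the image of the stabilizer of $e$ in $Q$. A torus matching at $e$ is induced by exactly $m_e$ piece matchings on its initial side.

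Let $a_v$ be $|H_v/N_v|$ times the number of pieces of $M$ in the $Q$-orbit of $v$. The number of co-oriented tori of $M$ in the $Q$-orbit of $e$ is $a_v/(m_ef_e)$. Reversing the co-orientations shows that
$$m_e/a_v=m_{\bar e}/a_w.$$

Let $a$ be a common multiple of the $a_v$. Take $a/a_v$ copies of every piece matching in the orbit of $v$. Each torus matching then occurs exactly as often as its reverse, so we can pair the occurrences.

Gluing the domains according to this pairing gives a finite cover of $M$. Gluing the ranges gives a finite cover of $M'$. On each gluing torus, the two piece matchings induce the same map of fundamental groups, so they are isotopic. They therefore combine to a diffeomorphism between the covers. Restrict to a connected component. ∎

### 9.2. Proof of Theorem B(2)

Use Section 4 with $K=\mathbb Q(\sqrt{-2})$, $k=1$, $p_0=7$ and $p_1=5$. The class number is one, and $\mathbb P^1(\mathcal O/5)$ has $26$ points.

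Let $A$ be the truncated principal congruence manifold of level $7$. Let $B$ and $C$ be two copies of the one of level $35$. The cusp lattices are $7\mathcal O$ for $A$, and $35\mathcal O$ for $B$ and $C$. Let $W$ be the double of $A$.

Form a closed manifold from copies of $A$, $B$ and $C$ by these rules:

* glue each cusp of $B$ with $z_1=1$ to a cusp of $A$, with linear part $a\mapsto a/5$;
* glue each cusp of $B$ with $z_1=0$ to a cusp of $C$, with linear part $a\mapsto a$.

Choose the numbers of copies so that all cusps are used, and let $V$ be a connected component. Both $V$ and $W$ are cusp-decomposable. They are orientable; for $V$, reverse the orientation of the copies of $B$.

**The groups are quasi-isometric.** We map the blocks of $\widetilde V$ to those of $\widetilde W$ by standard matrices. We use size $0$ on $A$-blocks and size $1$ on $B$- and $C$-blocks. On $B$-blocks we also require the kernel line $\kappa$ modulo $5$ to differ from $\infty$.

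By (4), such a matrix on a $B$-block has $\lambda=1/5$ at all cusps facing $A$. This is consistent with $\lambda=1$ on the $A$ side. On walls between $B$ and $C$ we have $\lambda=5^{\pm1}$. So Lemma 4.2(b) extends the map across every wall, provided we can keep $\kappa\ne\infty$ on entering a $B$-block at a cusp $\xi$.

If $\lambda=5$, the wall faces $C$, so $\kappa\equiv\xi\not\equiv\infty$. If $\lambda=1/5$, then $\kappa\not\equiv\xi$. Precomposing with a suitable $n_\xi(a)$, $a\in\mathcal O$, then moves $\kappa$ away from $\infty$. Correct the translation parts as in Section 8, and apply Remark 4.3 and Lemma 2.1.

**The groups are not commensurable.** Suppose the group of a finite cover $\widehat V$ is isomorphic to a finite-index subgroup of $\pi_1W$. By (KL) and (S) we get an equivariant family of maps $g_X$. So each piece of $\widehat V$ has a number $\delta$, and each of its cusps has a number $\tau$. Across the gluing tori, $\tau_B=\tau_C$ and $\tau_B=\tau_A-1$.

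Let $m\ge1$ be the maximum of the numbers $\delta$ over $B$- and $C$-pieces and the numbers $\delta+1$ over $A$-pieces. Call a $B$- or $C$-piece *maximal* if $\delta=m$. There is a maximal $B$-piece: if the maximum is attained on an $A$- or $C$-piece, cross a cusp with $\tau=-\delta$.

On a maximal $B$-piece we have $\kappa\ne\infty$. Otherwise a cusp with $\tau=m$ would lead to an $A$-piece with $\delta\ge m+1$.

Give each cusp $\xi$ of a piece the *weight* $[n_\xi(\mathcal O):\Gamma_\xi]$, where $\Gamma$ is the group of the piece. The two sides of a torus between $B$ and $C$ have equal weights. The total weight of a $\Gamma$-invariant set $Z$ of cusps is the number of cosets $\Gamma\gamma$ in $\mathrm{PSL}_2(\mathcal O)$ with $\gamma\infty\in Z$. The group $\mathrm{PSL}_2(\mathcal O)$ is transitive on $\mathbb P^1(\mathcal O/5^m)$. So if $Z$ is defined modulo $5^m$, its share of the weight equals its density in $\mathbb P^1(\mathcal O/5^m)$.

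Let $w_B>0$ and $w_C$ be the total cusp weights of the maximal $B$- and $C$-pieces. A torus between $B$ and $C$ with $\tau=\pm m$ has maximal pieces on both sides. We count the weight of these tori from each side.

* By (3), the condition $\tau=m$ selects a single point of $\mathbb P^1(\mathcal O/5^m)$. On a maximal $B$-piece all such cusps face $C$. Hence $w_B=w_C$.
* The condition $\tau=-m$ means $\xi\not\equiv\kappa$. On the $B$ side we must also exclude $\infty$. Hence $\frac{24}{26}w_B=\frac{25}{26}w_C$.

These two equations contradict $w_B>0$. ∎

Both groups are torsion-free, so they are not virtually isomorphic in the sense of [Ku] either.
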